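\documentclass[10pt,conference]{IEEEtran}
\usepackage{amsfonts,amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newcommand{\Csum}{C_{\text{sum}}}
\newcommand{\E}{\mathbf{E}}
\newcommand{\tr}{\operatorname{tr}}
\begin{document}

\title{A Weak Gaussian Interference Channel Whose Sum Capacity Is an Uncomputable Number}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The sum capacity is determined exactly for a family of single-antenna Gaussian interference networks with arbitrarily small powers and cross gains. It is achieved by Gaussian block inputs with interference treated as noise. For one such network, with rational signal-to-noise and interference-to-noise ratios, the sum capacity is shown to be an uncomputable real number.
\end{abstract}

\section{Introduction}
When two links disturb each other only slightly, the receivers lose nothing by ignoring the structure of the interference, and the sum capacity is given by a short formula. What happens in a larger network whose links are all weak? If treating interference as noise is still optimal, can the sum capacity at least be evaluated? This paper shows that it may be impossible to evaluate, even for a single, completely specified network.

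For two users, the sum capacity under low interference was found by Annapureddy and Veeravalli \cite{AV08}, Shang, Kramer and Chen \cite{SKC}, and Motahari and Khandani \cite{MK}, and the capacity region is known to within one bit \cite{ETW}. The case of more users is raised at the end of \cite{AV08}. Exact results for it cover small total interference, degraded channels and some other special classes \cite{AV09,Jose,Tuninetti}.

Negative results are known for related problems. Optimal power control is NP-hard \cite{LuoZhang}, and the solvability of network coding problems is undecidable \cite{Li}. A colored Gaussian noise channel can have an uncomputable capacity \cite{Boche}, but there the noise spectrum is itself an infinite object. The theorem $\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP} shows that no algorithm approximates the values of all nonlocal games, and a restricted quantum zero-error capacity is also uncomputable \cite{BMZ}. None of these results concerns the Shannon capacity of a memoryless Gaussian network.

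The present paper has two parts. The first is an exact converse, valid for all codes, which identifies the sum capacity of certain networks with the optimum of an Ising model whose spins are matrices. Its main ingredient is a rigidity inequality for independent inputs whose constants do not depend on the block length. The second part uses $\mathrm{MIP}^*=\mathrm{RE}$ to build one finite model whose optimum encodes the whole halting problem.

\section{Interference Channel Model}
The $K$-user real channel in standard form is
\[
Y_j=X_j+\sum_{k\ne j}h_{jk}X_k+Z_j,\qquad j=1,\dots,K,
\]
with memoryless unit-variance Gaussian noise and power constraints $P_k$. Messages are independent, the error criterion is the average one, and rates are in nats. Fano's inequality and random coding over blocks give \cite{Ahlswede}
\begin{equation}\label{multi}
\Csum=\sup_n\,\sup\ \frac1n\sum_k I(X_k;Y_k),
\end{equation}
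where the inner supremum is over independent $X_k\in\mathbb R^n$ with $\E|X_k|^2\le nP_k$. The inputs may be taken centered.

Let $C_n^G$ denote the inner supremum restricted to Gaussian vectors. It is the best sum rate for Gaussian inputs on $n$-symbol blocks when interference is treated as noise.

\subsection{Notation}
We write $|\cdot|$ for the Euclidean and Hilbert--Schmidt norms. For $n\times n$ matrices, $\tau=\frac1n\tr$ and $\|A\|^2=\tau(A^*A)$. Projections are orthogonal projections, and a \emph{reflection} is a Hermitian matrix with square $I$.

With $Z$ standard Gaussian, put
\begin{align*}
f_s(X)&=I(X;\sqrt sX+Z),\\
D_s(X\|N)&=D\big(\sqrt sX+Z\,\|\,\mathcal N(0,I+sN)\big).
\end{align*}
If $X$ is centered with covariance $\Sigma$, then
\begin{multline}\label{cross}
f_s(X)=\tfrac12\log\det(I+sN)\\
+\tfrac s2\tr\big[(I+sN)^{-1}(\Sigma-N)\big]-D_s(X\|N).
\end{multline}
For independent vectors we use
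\begin{align}
f_s(X+X')&\le f_s(X)+f_s(X'),\label{sub}\\
\textstyle\sum_{l=1}^m f_s(X_l)&\le m\,f_s\big(m^{-1/2}\textstyle\sum_l X_l\big).\label{epi}
\end{align}
The second is Lieb's form of the entropy power inequality \cite{DCT}. We also use the I-MMSE relation \cite{GSV}: if $V=\sqrt rX+Z$ with $Z$ independent of $(X,Y)$, then $\frac{d}{dr}I(X;V|Y)=\frac12\mathrm{mmse}(X|Y,V)$.

\section{Networks with Weak Links}
A real number is \emph{computable} if some algorithm approximates it to every requested precision.

\begin{theorem}\label{main}
For every $\epsilon>0$ there is a Gaussian interference channel with finitely many users, rational powers $P_k\in(0,\epsilon]$ and rational squared cross gains $h_{jk}^2\le\epsilon$, such that $\Csum=\sup_nC_n^G$ and $\Csum$ is not computable.
\end{theorem}

\subsection{Existing Bounds}
The numbers $C_n^G$ are uniformly computable, so the sum capacity in Theorem~\ref{main} can be approached from below. It follows that no computable sequence of upper bounds converges to it. In particular, no effective refinement of the genie-aided bounds of \cite{AV09,Tuninetti,Nam} is tight for this channel, and no capacity formula that can be evaluated numerically covers it. Moreover, no finite $n$ attains $\sup_nC_n^G$.

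There is no conflict with the low interference theorems. Each link is weak, but the squared cross gains at a receiver can add up to one.

\subsection{Proof of Theorem~\ref{main}}
A \emph{spin model} is a finite graph with an integer $J_{uv}$, possibly zero, on each edge. For reflections $\sigma=(\sigma_u)$ of any common size, define
\[
\mathcal E(\sigma)=\sum_{uv}J_{uv}\,\tau(\sigma_u\sigma_v),\qquad
\kappa(\sigma)=\sum_{uv}\|[\sigma_u,\sigma_v]\|^2,
\]
with both sums over edges. The model is \emph{stable with value $\omega$} if
\begin{itemize}
\item[(S1)] there is a $C_*$ such that $\mathcal E(\sigma)\le\omega+C_*\kappa(\sigma)$ for all $\sigma$ of all sizes;
\item[(S2)] along some sequence, $\kappa(\sigma)\to0$ and $\mathcal E(\sigma)\to\omega$.
\end{itemize}

\begin{theorem}\label{exact}
Given $\epsilon>0$ and a stable spin model with value $\omega$, there is a channel with rational $P_k\in(0,\epsilon]$ and rational $h_{jk}^2\le\epsilon$ for which
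\[
\Csum=\sup_nC_n^G=\alpha+\beta\omega .
\]
Here $\alpha$ and $\beta>0$ are rational linear combinations of logarithms of rational numbers.
\end{theorem}

\begin{theorem}\label{spin}
There is a stable spin model whose value is not computable.
\end{theorem}

Since $\alpha$ and $\beta$ are computable, these two results imply Theorem~\ref{main}. They are proved in the next two sections.

\section{Sum Capacity of Spin Networks}
Fix rationals $0<P\le\min(1,\epsilon)$ and $0<g\le\min(\frac12,\epsilon)$.

\subsection{The Network}
\subsubsection{Pairs}
Each vertex $u$ has two users $X_u^+,X_u^-$ of power $P/2$. Their receivers see $X_u^++Z$ and $X_u^-+X_u^++Z$. Their two terms in \eqref{multi} add up to $f_1(X_u^++X_u^-)$.

\subsubsection{Monitors}
A monitor is a user of power $P$ who interferes with nobody. If its receiver sees interference $W$ with $\E|W|^2\le n\iota$, its term in \eqref{multi} is at most
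\begin{equation}\label{monitor}
\tfrac n2\log(1+P+\iota)-f_1(W).
\end{equation}
If $W$ is Gaussian with covariance $N\preceq(P+\iota)I$ and $\tau(N)=\iota$, the input covariance $(P+\iota)I-N$ gives equality.

Each $X_u^\pm$ has a monitor with $W=\sqrt g\,X_u^\pm$ and $\iota=gP/2$.

\subsubsection{Links}
For signs $\varepsilon,\varepsilon'$, an \emph{$a$-link} on the edge $uv$ is a monitor with
\[
W=\sqrt{a/P}\,(X_u^\varepsilon+X_v^{\varepsilon'}),\qquad\iota=a.
\]
Every edge gets an $a_0$-link for each of the four sign pairs. It also gets $|J_{uv}|$ \emph{couplers}. A coupler consists of two $a$-links for each sign pair with $\varepsilon\varepsilon'=\chi$, and one $b$-link for each sign pair with $\varepsilon\varepsilon'=-\chi$.

The rationals $a_0,a,b$ will be small, with $a<b$ and
\begin{equation}\label{neutral}
\frac{2a}{1+2a}+\frac b{1+b}=\frac{2a}{1+a}+\frac b{1+2b}.
\end{equation}
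For $a=2/(x-3)$ and $b=2/(y-3)$, this is the Pell equation $x^2-2y^2=-1$. Its solutions are odd and arbitrarily large, so \eqref{neutral} has arbitrarily small solutions with $1/a$ and $1/b$ integers.

Put
\[
\lambda(a)=\log\frac{(1+a)^2}{1+2a},\qquad \beta=\frac{|2\lambda(a)-\lambda(b)|}4=O(b^2).
\]
We have $\beta>0$, since otherwise $(1/b+1)^2-1$ would be a perfect square. Let $\chi$ be the sign of $J_{uv}\,(2\lambda(a)-\lambda(b))$.

\subsection{Rigid Pairs}
A pair and its two monitors do best when the two inputs are Gaussian on complementary subspaces. We need this with an error \emph{linear} in the rate loss.

Let $Z_w$ be a standard Brownian motion in $\mathbb R^n$, independent of the inputs. The following lemma, proved in the Appendix, is a form of the worst-case noise and mismatched estimation results of \cite{DC,Verdu}.

\begin{lemma}\label{decay}
Let $X$ be centered with finite variance, and let $p>0$. Put $Y_w=X+Z_w$ and
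\[
\xi_w=\frac{p+w}{w}\Big(\E[X|Y_w]-\frac p{p+w}Y_w\Big).
\]
Then $\E[\xi_w|Y_{w'}]=\xi_{w'}$ for $w<w'$. For $0<s<s'$,
\begin{align*}
D_s(X\|pI)&\le\frac{s(1+s'p)}{s'(1+sp)}\,D_{s'}(X\|pI),\\
\E|\xi_{1/s}|^2&\le\frac{2(1+sp)(1+s'p)}{s'-s}\,D_{s'}(X\|pI).
\end{align*}
\end{lemma}

\begin{lemma}[Rigid Pair]\label{rigid}
Let $X_1,X_2$ be independent and centered, with covariances satisfying $\tr(\Sigma_1+\Sigma_2)\le nP$. Put $\Gamma(s)=\frac n2\log(1+sP)$ and $S=X_1+X_2$, and define $\eta$ by
\[
n\eta=\Gamma(1)-\Gamma(g)-f_1(S)+f_g(X_1)+f_g(X_2).
\]
Then $\eta\ge0$, and there are real projections with $\Pi_1+\Pi_2=I$ such that
\[
nP-\sum_i\tr(\Pi_i\Sigma_i)=O(n\eta),\quad D_g(X_i\|P\Pi_i)=O(n\eta).
\]
The constants depend only on $P$ and $g$.
\end{lemma}

\begin{IEEEproof}
Define
\[
e(s)=\Gamma(s)-f_s(S),\qquad \varphi(s)=\sum_if_s(X_i)-\Gamma(s),
\]
and $\psi(s)=\varphi(s)+e(s)$. Then $\psi\ge0$ by \eqref{sub}. By \eqref{cross} and Lemma~\ref{decay},
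\[
0\le e(s)\le\frac{s(1+P)}{1+sP}\,e(1),\qquad s\le1 .
\]
Since $n\eta=e(1)-e(g)+\psi(g)$, we obtain $\eta\ge0$. We also obtain that $\psi(g)$, $\varphi(g)$ and $e(s)$, $s\le1$, are $O(n\eta)$. Hence $\varphi\ge-O(n\eta)$ on $[0,1]$.

\emph{Step 1: side information.}
As in the pinning technique of \cite{Montanari,Eldan}, reveal $V=(V_1,V_2)$, where $V_i$ is $\sqrt rX_i$ plus fresh standard noise. The inputs remain independent given $V$. Let
\[
\psi(r,s)=\sum_iI(X_i;X_i+Z_{1/s}|V)-I(S;S+Z_{1/s}|V),
\]
which is nonnegative and equals $\psi(s)$ at $r=0$. The I-MMSE relation gives
\begin{multline}\label{pin}
-2\,\partial_r\psi(r,s)=\sum_i\E\big|\E[X_i|X_i+Z_{1/s},V]\\
-\E[X_i|S+Z_{1/s},V]\big|^2 .
\end{multline}

Put $p_r=P/(1+rP)$. The I-MMSE relation also gives
\begin{equation}\label{mm}
\textstyle\sum_i\mathrm{mmse}(X_i|V)=np_r+2\varphi'(r).
\end{equation}
Let $D(r)$ be the average over $V$ of $D_g(S-\E[S|V]\,\|\,p_rI)$, computed under the conditional law. Apply \eqref{cross} conditionally, and use
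$I(X_i;X_i+Z_{1/g}|V)=f_{r+g}(X_i)-f_r(X_i)$. This gives
\begin{equation}\label{gron}
D(r)=\psi(r,g)+\varphi(r)-\varphi(r+g)+\frac{g\,\varphi'(r)}{1+gp_r}.
\end{equation}

For $0\le r\le g$ we have $D(r)\ge0$, $\psi(r,g)\le\psi(g)$ and $\varphi(r+g)\ge-O(n\eta)$. So for a large constant $C$, the function $\tilde\varphi=\varphi+Cn\eta$ is nonnegative and satisfies $\tilde\varphi'\ge-(2/g)\tilde\varphi$. Hence $\tilde\varphi(r)\le\exp(2)\,\tilde\varphi(g)$.

Thus $\varphi$ and $\psi$ are $O(n\eta)$ on $[0,g]$, and $\varphi'\ge-O(n\eta)$ there. It follows that $\int_0^g|\varphi'|$ is $O(n\eta)$, and by \eqref{gron} so is $\int_0^gD(r)\,dr$.

By averaging, we can fix $r\in[0,g/2]$ at which all of the following are $O(n\eta)$: $D(r)$, $\varphi'(r)$, and, for both $s\in\{g/2,g/8\}$, $\varphi'(r+s)$ and the right side of \eqref{pin}.

\emph{Step 2: the estimators are linear in the noise.}
Write $p=p_r$, and let $w\in\{w_1,w_2\}=\{2/g,8/g\}$. Let $\xi_{i,w}$ be the vector of Lemma~\ref{decay} for $X_i-\E[X_i|V]$, given $V$.

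Comparing the optimal and the linear estimator gives
\begin{multline*}
\E|\xi_{i,w}|^2=\mathrm{mmse}(X_i|V)+np^2/w\\
-\big(\tfrac{p+w}w\big)^2\mathrm{mmse}(X_i|V,X_i+Z_w).
\end{multline*}
Using \eqref{mm} at $r$ and at $r+1/w$, we get
\begin{equation}\label{norm}
\textstyle\sum_i\E|\xi_{i,w}|^2=np^2/w+O(n\eta).
\end{equation}
Next, combine the bound on \eqref{pin} with Lemma~\ref{decay}, applied conditionally to $S$ with $s'=g$. This gives
\begin{equation}\label{fe}
\E\big|\xi_{1,w}+\xi_{2,w}+(p/w)Z_w\big|^2=O(n\eta).
\end{equation}

Let $\zeta_{i,w}$ be the conditional mean of $\xi_{i,w}$ given $V$ and the path $Z$. It is a function of $(V_i,Z_w)$ and has mean zero given $V$. Given $(V,Z)$, the vectors $\xi_{1,w}$ and $\xi_{2,w}$ are independent, so their conditional variances add. By \eqref{fe},
\[
\E|\xi_{i,w}-\zeta_{i,w}|^2=O(n\eta).
\]
By orthogonality, inner products of the $\zeta$'s and of the $\xi$'s therefore differ by $O(n\eta)$.

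Lemma~\ref{decay} gives $\E[\xi_{i,w_1}^\top\xi_{i,w_2}]=\E|\xi_{i,w_2}|^2$. Put $\mu_i=\sqrt{w_1}\,\zeta_{i,w_1}$ and $\nu_i=\sqrt{w_2}\,\zeta_{i,w_2}$. Then \eqref{norm} yields
\[
\textstyle\sum_i\E\big[|\mu_i|^2+|\nu_i|^2-4\mu_i^\top\nu_i\big]=O(n\eta).
\]
The normalized noises $Z_{w_1}/\sqrt{w_1}$ and $Z_{w_2}/\sqrt{w_2}$ have correlation $\frac12$. Expand $\mu_i$ and $\nu_i$ in Hermite polynomials of these, given $V$. Degree $k\ge1$ contributes
\[
|\mu_{i,k}|^2+|\nu_{i,k}|^2-2^{2-k}\mu_{i,k}^\top\nu_{i,k},
\]
where $\mu_{i,k},\nu_{i,k}$ are the coefficient vectors. This is nonnegative for $k=1$, and at least $\frac12(|\mu_{i,k}|^2+|\nu_{i,k}|^2)$ for $k\ge2$. So the nonlinear part of $\zeta_{i,w_1}$ has mean square $O(n\eta)$.

\emph{Step 3: the projections.}
Let $w=w_1$ and $q=r+1/w$. Let $p_qB_i(V_i)$ be the error covariance of $X_i$ given $(V,X_i+Z_w)$, conditional on $V$. Then $0\preceq B_i\preceq O(1)I$.

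By the orthogonality principle, this error covariance equals the conditional cross-covariance of the estimate with $Z_w$. Hence the linear part of $\zeta_{i,w}$ is $(p/w)(B_i-I)Z_w$.

Now \eqref{fe} gives $\E|B_1+B_2-I|^2=O(n\eta)$. Since $B_1$ and $B_2$ are independent, each is within $O(n\eta)$ in mean square of its mean $\bar B_i$. Equations \eqref{fe}, \eqref{norm} and \eqref{mm} then give, respectively,
\begin{gather*}
|\bar B_1+\bar B_2-I|^2=O(n\eta),\\
\textstyle\sum_i|I-\bar B_i|^2=n+O(n\eta),\qquad \sum_i\tr\bar B_i=n+O(n\eta).
\end{gather*}
Expanding the squares shows that $\tr(\bar B_1\bar B_2)=O(n\eta)$. Since the $\bar B_i$ are bounded and positive semidefinite, $|\bar B_1\bar B_2|^2=O(n\eta)$ as well.

Thus $M=\bar B_1-\bar B_2$ satisfies $\tr M^2=n+O(n\eta)$ and $|M^2-I|^2=O(n\eta)$. For real $x$ we have $2|x|\ge1+x^2-(x^2-1)^2$. So the trace norm of $M$ is at least $n-O(n\eta)$.

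Let $\Pi_1$ project onto the positive eigenspaces of $M$, and let $\Pi_2=I-\Pi_1$. Then
\[
\textstyle\sum_i\tr(\Pi_i\bar B_i)\ge n-O(n\eta).
\]
The matrix $p_q\bar B_i$ is the error covariance of $X_i$ at signal-to-noise ratio $q$. Comparing with a linear estimator,
\[
p_q\tr(\Pi_i\bar B_i)\le(p_q/P)^2\tr(\Pi_i\Sigma_i)+qp_q^2\tr\Pi_i .
\]
Summing over $i$ gives the first claim.

Finally, sum \eqref{cross} over $i$ with $s=g$ and $N=P\Pi_i$. The trace terms add up to $O(n\eta)$ by the first claim. So $\sum_iD_g(X_i\|P\Pi_i)=-\varphi(g)+O(n\eta)=O(n\eta)$.
\end{IEEEproof}

\subsection{Neutral Links}
Apply Lemma~\ref{rigid} to each pair. This gives $\eta_u$, projections $\Pi_u^\pm$, and reflections $\sigma_u=\Pi_u^+-\Pi_u^-$. Below, the constants do not depend on $n$, the inputs, $a_0$, $a$ or $b$. Put
\begin{align*}
\gamma_0&=2\log(1+a_0)-\lambda(a_0)/2,\\
\gamma_1&=2\log(1+a)+\log(1+b)-(2\lambda(a)+\lambda(b))/4 .
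\end{align*}

\begin{lemma}[Neutral Links]\label{links}
Let $uv$ be an edge, $k=\|[\sigma_u,\sigma_v]\|$ and $\eta=\eta_u+\eta_v$. For some $c>0$ and all small $a_0,a,b$, the sum of $f_1(W)/n$ over the four $a_0$-links is at least
\[
\gamma_0+ca_0^4k^2-O(a_0\eta+a_0^7k^2).
\]
The sum over a coupler is at least
\[
\gamma_1-\mathrm{sgn}(J_{uv})\,\beta\,\tau(\sigma_u\sigma_v)-O(b\eta+bk^2).
\]
For Gaussian inputs with covariances $P\Pi^\pm$, the two sums equal $\gamma_0$ and $\gamma_1-\mathrm{sgn}(J_{uv})\beta\tau(\sigma_u\sigma_v)$, up to $O(k^2)$.
\end{lemma}

\begin{IEEEproof}
Consider an $a$-link between inputs $X,X'$ with projections $\Pi,\Pi'$. Put $\delta=\Sigma-P\Pi$ and $\delta'=\Sigma'-P\Pi'$. Apply \eqref{cross} to $W$ with $s=1$ and $N=a(\Pi+\Pi')$, and treat the three terms in turn.

\emph{The determinant.}
With $x=\Pi\Pi'\Pi$ and $\theta=a^2/(1+a)^2$, a Schur complement gives
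\[
\tau\log(I+N)=\tau(\Pi+\Pi')\log(1+a)+\tau\log(I-\theta x).
\]
On $[0,1]$, the function $\log(1-\theta x)+\lambda(a)x$ vanishes at both ends and lies between $\frac12\theta^2x(1-x)$ and $\theta^2x(1-x)$. Also $\tau(x-x^2)=k^2/32$. Finally,
\[
\sum_{\varepsilon\varepsilon'=\pm1}\tau(\Pi_u^\varepsilon\Pi_v^{\varepsilon'})=\tfrac12\big(1\pm\tau(\sigma_u\sigma_v)\big).
\]
Summing over the links gives the main terms and the Gaussian statement.

\emph{The divergence.}
Up to additional Gaussian noise of variance at least $\frac12$, the vector $W+Z$ is $\sqrt{a/(Pg)}$ times the sum of $\sqrt gX+Z'$ and $\sqrt gX'+Z''$. Couple these two vectors optimally to their Gaussian references. Talagrand's inequality \cite{Talagrand} and Lemma~\ref{rigid} bound the mean square distance by $O(n\eta)$. By convexity of divergence, $D_1(W\|N)=O(an\eta)$.

\emph{The trace.}
Over a group of links, the terms involving a given input $X$ of $u$ add up to $\tr(L\delta)/(2P)$ for a symmetric matrix $L$. The inputs of $v$ are treated in the same way. We split $L=L_0+L_1$, where $L_0$ commutes with $\Pi$ and acts on its range as a scalar that is the same for $X_u^+$ and $X_u^-$. Put $\mu=a_0$ for the $a_0$-links and $\mu=b$ for a coupler. Both parts will have operator norm $O(\mu)$.

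For the $a_0$-links, put $N_0=(1+a_0/2)I+a_0\Pi$. Then
\[
L=\sum_\pm a_0\big(N_0\pm\tfrac{a_0}2\sigma_v\big)^{-1}
=2a_0\big(N_0-\tfrac{a_0^2}4\sigma_vN_0^{-1}\sigma_v\big)^{-1}.
\]
Define $L_0$ by replacing $\sigma_vN_0^{-1}\sigma_v$ with $N_0^{-1}$. This gives $\|L_1\|=O(a_0^4k)$.

For a coupler,
\[
L=2a(I+a\Pi+a\Pi')^{-1}+b\big(I+b\Pi+b(I-\Pi')\big)^{-1},
\]
where $\Pi'$ is one of $\Pi_v^\pm$. Define $L_0$ by replacing $\Pi'$ with a projection that commutes with $\Pi$ and lies within $O(k)$ of $\Pi'$. On the range of $\Pi$, the eigenvalues of $L_0$ are the two sides of \eqref{neutral}, so they are equal. Here $\|L_1\|=O(bk)$.

By the first claim of Lemma~\ref{rigid}, the terms $\tr(L_0\delta)$ for $X_u^+$ and $X_u^-$ add up to $O(\mu n\eta)$.

For $L_1$, use the Donsker--Varadhan inequality for $D_g(X\|P\Pi)$ with the test functions $\pm c'y^\top L_1y/\mu$, where $c'$ is a small constant. The Gaussian moment generating function gives
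\[
|\tr(L_1\delta)|=O\big(\mu D_g(X\|P\Pi)+n\|L_1\|^2/\mu\big).
\]
These are the stated errors.
\end{IEEEproof}

\subsection{Proof of Theorem~\ref{exact}}
Let $\alpha$ be the sum of $\frac12\log\frac{1+P}{1+gP}$ over vertices and $\frac12\log(1+P+\iota)$ over monitors, minus the sum of $\gamma_0+|J_{uv}|\gamma_1$ over edges.

By \eqref{monitor} and Lemma~\ref{links}, any independent inputs satisfy
\begin{multline*}
\frac1n\sum_kI(X_k;Y_k)\le\alpha+\beta\mathcal E(\sigma)-\big(1-O(a_0+b)\big)\sum_u\eta_u\\
-\big(ca_0^4-O(a_0^7+b)\big)\kappa(\sigma).
\end{multline*}
Here the constants may also depend on the spin model. By (S1), $\beta\mathcal E\le\beta\omega+O(b^2)\kappa$. Choose $a_0$ small, and then $a,b$ small, all at most $\epsilon P$ and at most $P$. The right side is then at most $\alpha+\beta\omega$, which proves the converse.

For achievability, take the sequence in (S2). Make the matrices real by doubling their size, and replace $\sigma_u$ by $\sigma_u\oplus(-\sigma_u)$. Neither $\mathcal E$ nor $\kappa$ changes, and now $\tau(\sigma_u)=0$. Give $X_u^\pm$ the covariance $P(I\pm\sigma_u)/2$, and let the monitors attain \eqref{monitor}. The sum rate is $\alpha+\beta\mathcal E-O(\kappa)$, which tends to $\alpha+\beta\omega$.

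It remains to weaken the unit gain inside each pair. Take $m\ge1/\epsilon$ copies of the network. Wherever $X_u^+$ is heard as interference, in any copy, replace it by
\[
\bar X_u^+=m^{-1/2}\textstyle\sum_{l=1}^mX_{u,l}^+ .
\]
All squared cross gains are now at most $\epsilon$.

By \eqref{epi}, the terms of the users $X_{u,l}^+$ in \eqref{multi} add up to at most $mf_1(\bar X_u^+)$. So the whole sum is at most a sum of $m$ expressions for the original network, each with the admissible inputs $\bar X_u^+$. Equality holds for Gaussian inputs with the same covariances in every copy. The sum capacity is therefore $m(\alpha+\beta\omega)$, which has the required form.\hfill$\blacksquare$

\section{A Stable Model with Uncomputable Value}
\subsection{Systems of Projections}
A \emph{system} has finitely many variables, to be assigned projections of a common size, and finitely many relations of two types:
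\begin{itemize}
\item[(B)] certain variables commute, and their joint values lie in a given set of binary strings;
\item[(C)] $E'=(2E''-I)E(2E''-I)$.
\end{itemize}
Each relation is a finite list of polynomial identities. The \emph{violation} $\delta$ of an assignment is the sum of their squared errors in $\|\cdot\|$.

A \emph{hypergraph} specifies the system in which the projections in each edge are mutually orthogonal and add up to $I$. The next two lemmas are proved in the Appendix.

\begin{lemma}\label{reduce}
Suppose a system with a variable $F$ satisfies $\tau(F)\le\Omega+C\delta$ for all assignments, and that $\delta\to0$ and $\tau(F)\to\Omega$ along some sequence. Then there is a stable spin model with value in $2\Omega+\mathbb Z$.
\end{lemma}

\begin{lemma}\label{switch}
From a Turing machine $M$ one can compute a hypergraph $\mathcal G_M$, a vertex $s_M$ and an integer $C_M$ with these properties.
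\begin{enumerate}
\item There is an exact scalar solution with $E_{s_M}=0$. If $M$ halts, there is an exact matrix solution with $E_{s_M}=I$.
\item Suppose $M$ does not halt. Let $Q$ and $E_v$ be projections such that $\|E_vQ-E_v\|$, $\|E_uE_v\|$ and $\|\sum_{v\in e}E_v-Q\|$ are at most $\rho$, for all edges $e$ and distinct $u,v\in e$. Then $\tau(E_{s_M})\le C_M\rho^2$.
\end{enumerate}
\end{lemma}

We also need the fact that traces of projections have only second-order errors.

\begin{lemma}\label{rank}
Let $E,E_1,\dots,E_m$ be projections.
\begin{enumerate}
\item If $\|E-\sum_lE_l\|\le\rho$, then $\tau(E)\le\sum_l\tau(E_l)+\rho^2$.
\item If $\|E_lEE_{l'}-1_{\{l=l'\}}E_l\|\le\rho$ for all $l,l'$, then $\sum_l\tau(E_l)\le\tau(E)+m^2\rho^2$.
\end{enumerate}
\end{lemma}
\begin{IEEEproof}
By the Eckart--Young theorem, a projection of rank $d$ is at squared Hilbert--Schmidt distance at least $d-d'$ from every matrix of rank $d'$. Apply this to $E$ and $\sum_lE_l$. Then apply it to $\bigoplus_lE_l$ and the block matrix $(E_lEE_{l'})_{l,l'}$.
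\end{IEEEproof}

\subsection{The Construction}
We fit the infinitely many systems $\mathcal G_M$ into one finite system, with weights small enough to make the errors summable. Fixed-size encodings with undecidable exact feasibility appear in \cite{FMS}, and a related weighting of relations appears in \cite{MSZ}. Storing a computation in a tiling is classical \cite{Berger}.

\subsubsection{A machine}
Number the vertices of the disjoint union of all the $\mathcal G_M$ by $0,1,2,\dots$, and identify vertex $i$ with cell $i$ of a one-sided tape. Fix a Turing machine whose states have four types: idle, add, test and pay. It treats $M=1,2,\dots$ in turn, as follows.

For each edge of $\mathcal G_M$ and each ordering of that edge, it takes one add step at each vertex of the edge, in that order, and then one test step. Afterwards it takes one pay step at the cell $s_M$, at a time $k_M\ge C_M$. All other steps are idle.

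The sequence $k_M$ is computable and increasing. Put
\begin{equation}\label{omega}
\Omega=\frac14\sum_{M\text{ halts}}128^{-k_M-1}.
\end{equation}
The base-$128$ digits of $4\Omega$ are $0$ or $1$, and they can be read from approximations to $\Omega$. So $\Omega$ is not computable.

Let $\theta(i,j)$ be the content of cell $i$ at time $j$, including the state if the head is there. For $i>j$, let $\theta(i,j)$ be a special blank $*$. The head never visits such a cell.

\subsubsection{The relations}
The system has projections $O,O',\Delta,A,A',B,G,H$, a projection $\Theta^x$ for each possible cell content $x$, reflections $R,R'$, and unitaries $T,T',U,V$. A reflection stands for $2E-I$ with $E$ a variable, and each unitary is a product of two reflections. Two unitaries are made to commute by making their factors commute.

Write $\bar O=I-O$, $\bar O'=I-O'$, $S=TT'$, $E^-=SES^*$ and $E^+=T'^*ET'$. The relations are these.
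\begin{enumerate}
\item[(R1)] $T,O,R$ commute with $T',O',R'$. Further, $A$ commutes with $T',O'$; $A'$ with $T,O$; $B$ with $T$; and $G$ with $T,O,\Delta$.
\item[(R2)] $O,O',R,R'$ commute with $\Delta^-$ and $G^-$. Also $ROR=\bar O$, $R'O'R'=\bar O'$, and
\[
\Delta=OO'+\bar O\bar O'\Delta^-,\qquad A\Delta=A'\Delta .
\]
\item[(R3)] The following Boolean implications hold. $OO'$ implies $\Theta^{\theta(0,0)}$. Each of $\bar OO'$ and $\bar O\bar O'(\Theta^*)^-$ implies $\Theta^*$. On $\bar O'\,T^*\bar OT$, the three tiles
\[
(\Theta^x)^-,\qquad T'\Theta^yT'^*,\qquad T^*T'\Theta^zT'^*T
\]
imply the tile that the transition rule produces from $x,y,z$. On $O$, the first of the three is replaced by the end of the tape.
\item[(R4)] For each type $\iota$, let $N^\iota$ be $(\bar O')^+$ times the sum of the tiles containing a state of that type. Then $BO'=0$, and
\begin{align*}
&(B^+-B-A)N^{\rm add}=BAN^{\rm add}=0,\\
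&(B-I)N^{\rm test}=B^+N^{\rm test}=0,\\
&(B^+-B)N^{\rm idle}=(B^+-B)N^{\rm pay}=0,\\
&\big(G-HUG^+U^*-1_{\{\iota={\rm pay}\}}VHV^*A\big)N^\iota=0 .
\end{align*}
\item[(R5)] $U,V,H$ commute with $T,T',O,O'$. Both $V$ and $H$ commute with $A$ and $UGU^*$. The projections $V^lHV^{-l}$, $0\le l<128$, are mutually orthogonal.
\end{enumerate}
Finally, $F=OO'G$.

To put these relations in the forms (B) and (C), introduce a variable for each conjugate, and for each product or orthogonal sum of commuting projections, that occurs. For example, the first line of (R4) says that $AN^{\rm add}$ and $BN^{\rm add}$ are orthogonal and have sum $B^+N^{\rm add}$.

\subsection{Proof of Theorem~\ref{spin}}
By Lemma~\ref{reduce}, it suffices to verify its two hypotheses for the number $\Omega$ in \eqref{omega}.

\subsubsection{Approaching $\Omega$}
Choose finitely many halting machines. By Lemma~\ref{switch} and a tensor product, there is a finite-dimensional exact solution $(A(i))_{i\ge0}$ of all the $\mathcal G_M$, with $A(s_M)=I$ for the chosen $M$ and $A(s_M)=0$ for the others.

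Adjoin a long register of $128$-level digits. Let $U$ shift the digits cyclically, let $V$ increment the first digit, and let $H$ project onto its value zero.

Let $B(j)$ be the sum of the $A(i)$ added before time $j$ since the last test. Let $G(j)=0$ after the last chosen pay time. Before that, define backwards
\[
G(j)=HUG(j+1)U^*+1_{\{j=k_M\text{ for some }M\}}VHV^*A(s_M).
\]
If the register is long enough, $UG(j+1)U^*$ does not involve the first digit. Then $G(j)$ is a projection, and $\tau(G(0))$ is the sum of $128^{-k_M-1}$ over the chosen $M$.

Next adjoin two cyclic binary strings of length $\ell$, as basis states. The unitaries $T,T'$ advance the strings by one place, $O,O'$ test whether the current bits are $1$, and $R,R'$ flip these bits. Every cyclic shift is a product of two reflections.

Let $i$ and $j$ be the distances back to the most recent $1$ in the two strings. On such a basis state, set
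\begin{gather*}
A=A(i),\quad A'=A(j),\quad B=B(j),\quad G=G(j),\\
\Delta=1_{\{i=j\}},\quad \Theta^x=1_{\{\theta(i,j)=x\}},
\end{gather*}
and set a variable to zero if an index it needs is undefined.

The relations can fail only where a string has at most one $1$. So $\delta\to0$ as $\ell\to\infty$. Also $\tau(F)=\tau(G(0))/4$, which tends to $\Omega$ as more machines are chosen.

\subsubsection{The linear upper bound}
Fix any assignment, with violation $\delta$. Put
\[
E_{i,j}=T^{-i}T'^{-j}E\,T'^jT^i,\qquad E_j=E_{j,j}.
\]
For each $k$, write $E\approx E'$ if $\|E-E'\|=O(4^k\sqrt\delta)$. The constant is independent of $k$ and of the assignment. ``Commutes'' is understood in the same sense.

All the factors below are contractions, so each use of a relation, or of a conjugate of one, costs $O(\sqrt\delta)$. In Step 2 the error at most triples from one row to the next, apart from terms polynomial in $k$. Every other step uses polynomially many relations and earlier conclusions. All errors are therefore $3^k\,\mathrm{poly}(k)\sqrt\delta$, as required.

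A contraction $E$ with $E\approx E^*\approx E^2$ is $\approx$ a projection. Let $t(E)$ be the normalized trace of a nearest projection. Lemma~\ref{rank} turns approximate decompositions into relations for $t$, with errors of size $e_k=O(16^k\delta)$.

\emph{Step 1: runs.}
Put $h_k=\bar O_k\cdots\bar O_1O_0$, define $h'_k$ in the same way from $O'$, and let $Q_k=h_kh'_k$. By the recursion in (R2),
\[
Q_k\approx\Delta_kh'_k\approx\Delta_kh_k .
\]
The first expression shows that $O_{k+1}$ and $R_{k+1}$ commute with $Q_k$. The second shows the same for $O'_{k+1}$, $R'_{k+1}$ and $G_k$.

By induction, $Q_{k+1}\approx\bar O_{k+1}\bar O'_{k+1}Q_k$ is approximately a projection. It is fixed by each factor of $h_{k+1}$ and $h'_{k+1}$, and by $\Delta_i$ for $i\le k+1$. The product $W_k=Q_kG_k$ is approximately a projection too.

The two flips $R_{k+1},R'_{k+1}$ commute with $Q_k$ and $G_k$. They permute the four joint values of $O_{k+1}$ and $O'_{k+1}$. Hence
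\begin{equation}\label{quarter}
t(Q_k)=4^{-k-1}+e_k,\qquad t(W_k)=4\,t(Q_{k+1}G_k)+e_k .
\end{equation}

Write $Q=Q_{k+1}$. For $i\le k$ we have $A_iQ\approx A'_iQ$, because $\Delta_i$ fixes $Q$. The left side is fixed by $h'_{k+1}$ and the right side by $h_{k+1}$. So $QA_iQ\approx A_iQ$, and $A_i$ commutes with $Q$.

\emph{Step 2: the computation.}
By (R3) and induction on $j$,
\[
\Theta^{\theta(i,j)}_{i,j}\,Q\approx Q\qquad(0\le j\le k,\ 0\le i\le k+1).
\]
Row $0$ and the cells with $i>j$ are covered by the rules for $\theta(0,0)$ and $*$. The cells with $i\le j$ are covered by the transition rule, which needs only columns up to $k+1$.

So if at time $j\le k$ the head is at cell $i$ in a state of type $\iota$, then $N^\iota_{i,j}Q\approx Q$. By (R1), $A_{i,j}\approx A_i$, $B_{i,j}\approx B_j$ and $G_{i,j}\approx G_j$. Thus (R4) holds on $Q$ for $A_i,B_j,B_{j+1},G_j,G_{j+1}$.

\emph{Step 3: the tests.}
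Let $k=k_M$. The relations for $B$ give $\sum_{v\in e}A_vQ\approx Q$ for every edge $e$ of $\mathcal G_M$. Each pair $u,v$ in an edge is added first in some ordering, so $A_uQA_vQ\approx0$.

Apply Lemma~\ref{switch} to the projections nearest to $Q$ and to the $A_vQ$. If $M$ does not halt, then, since $C_M\le k$,
\[
t(A_{s_M}Q)\le k\,e_k .
\]
In every case, $t(A_{s_M}Q)\le4^{-k-2}+e_k$ by \eqref{quarter}.

\emph{Step 4: the payment.}
The last line of (R4), at time $k$, gives
\[
QG_k\approx H\,UW_{k+1}U^*+1_{\{k=k_M\}}VHV^*\,A_{s_M}Q .
\]
By (R5), the first term has $128$ approximately orthogonal conjugates lying under $UW_{k+1}U^*$. The second has $128$ lying under $A_{s_M}Q$. Lemma~\ref{rank} and \eqref{quarter} give
\[
t(W_k)\le\tfrac1{32}\big[t(W_{k+1})+1_{\{k=k_M\}}\,t(A_{s_M}Q_{k+1})\big]+e_k .
\]
Iterate this, using $\tau(F)=t(W_0)+O(\delta)$ and $t(W_k)\le1$. The errors are weighted by $32^{-k}$, so
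\[
\tau(F)\le\sum_{M\text{ halts}}\frac{4^{-k_M-2}}{32^{k_M+1}}+O(\delta)\sum_{k\ge0}\frac{k+1}{2^k}=\Omega+O(\delta).
\]
This proves Theorem~\ref{spin}, and with it Theorem~\ref{main}.\hfill$\blacksquare$

\section{Conclusion}
Weak links and low powers do not by themselves make the sum capacity of an interference network accessible. For the networks constructed here, the optimal form of signaling is known: the inputs are Gaussian and each receiver treats interference as noise. The difficulty lies in choosing noncommuting covariance matrices over blocks of unbounded length, and for one network the resulting capacity is an uncomputable number.

The number of users is large and has not been optimized. The argument gives no information about two or three users, and the smallest $K$ for which Theorem~\ref{main} holds remains open.

\section*{Appendix}
{\em Proof of Lemma~\ref{decay}:}
Let $\rho_w$ be the score of $Y_w$. By Tweedie's formula, $\xi_w=Y_w+(p+w)\rho_w$. The identities $\E[\rho_w|Y_{w'}]=\rho_{w'}$ and $\E[Y_w|Y_{w'}]=Y_{w'}+(w'-w)\rho_{w'}$ give the first claim. Hence $u(w)=\E|\xi_w|^2$ is nonincreasing.

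By de Bruijn's identity,
\[
D_{1/w}(X\|pI)=\frac12\int_w^\infty\frac{u(x)\,dx}{(p+x)^2}.
\]
For $w=1/s$ and $w'=1/s'$, it follows that
\[
D_s\le\frac{u(w)}{2(p+w)},\quad
D_{s'}-D_s\ge\frac{u(w)}2\Big(\frac1{p+w'}-\frac1{p+w}\Big).
\]
Both inequalities of the lemma follow.

\smallskip
{\em Proof of Lemma~\ref{reduce}:}
In the first two steps, the old relations are algebraic consequences of the new ones. So the old violation is at most a constant times the new one. Conversely, assignments with vanishing violation extend to the new variables, after rounding the projections in each Boolean relation to commuting ones.

\emph{Removing (C)} (compare \cite{Slofstra}).
Adjoin a Mermin--Peres square \cite{Mermin} that commutes with all the old variables. This is a $3\times3$ array of reflections $m_{ij}$ that commute along rows and columns. Every row and column has product $I$, except that the last column has product $-I$. Computing $m_{33}$ in two ways shows that $z=m_{12}$ and $y=m_{21}$ anticommute. The square has a solution of size four, which we tensor with the old assignment.

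Let $z_\pm=(I\pm z)/2$ and $r=2E''-I$. Replace $E'=rEr$ by the requirement that $yr$ commute with $z_+E+z_-E'$. This uses only relations of type (B), with new variables for the products and the sum. Conjugating by $yr$, the requirement reads
\[
z_-(rEr-E')=0,\qquad z_+(rE'r-E)=0,
\]
which is equivalent to $E'=rEr$.

\emph{Passing to a hypergraph.}
Give each variable $E$ a complement $\bar E$ and the edge $\{E,\bar E\}$. For a Boolean relation on $E_1,\dots,E_m$, add a vertex $K_x$ for each allowed string $x$. Add the edge $\{K_x\}_x$ and, for each $i$, the edge $\{\bar E_i\}\cup\{K_x:x_i=1\}$. Then $E_i=\sum_{x_i=1}K_x$, which implies the relation.

\emph{Passing to spins.}
Take a spin $\sigma_v$ for each vertex, and one more spin $\sigma_0$. Join $\sigma_0$ to all the others, and join any two spins in a common hyperedge. Put
\[
\Lambda_e=\sum_{v\in e}\sigma_v+(\#e-2)\sigma_0,\qquad
\mathcal E'=\tau(\sigma_0\sigma_F)-C'\sum_e\|\Lambda_e\|^2,
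\]
where $C'$ is a large integer. Up to an integer constant, $\mathcal E'$ has the form $\mathcal E$. Taking $\sigma_0=I$ and $\sigma_v=2E_v-I$ gives (S2) with value $2\Omega-1$.

For (S1), let $d_v=(\sigma_v+\sigma_0\sigma_v\sigma_0)/2$, and let $\tilde\sigma_v$ be its sign, with $\mathrm{sgn}(0)=1$. Both commute with $\sigma_0$. We have
\[
\tau(I-d_v^2)=\|\sigma_v-d_v\|^2\le\kappa/4,\qquad \tau(\sigma_0\sigma_v)=\tau(\sigma_0d_v).
\]
Hence $E_v=(I+\sigma_0\tilde\sigma_v)/2$ is a projection, $\|\tilde\sigma_v-\sigma_v\|=O(\sqrt\kappa)$, and
\[
\tau(\sigma_0\sigma_F)=2\tau(E_F)-1+O(\kappa).
\]
Also $\|\sum_{v\in e}E_v-I\|=O(\|\Lambda_e\|+\sqrt\kappa)$. For distinct $u,v\in e$, up to $O(\sqrt\kappa)$,
\[
E_uE_v\Big(\sum_{w\in e}E_w-I\Big)=E_uE_v\Big(I+\sum_{w\in e\setminus\{u,v\}}E_w\Big).
\]
The last factor is $\succeq I$, so $\|E_uE_v\|$ obeys the same bound.

The violation is thus $O(\sum_e\|\Lambda_e\|^2+\kappa)$. For $C'$ large enough, the hypothesis gives $\mathcal E'\le2\Omega-1+O(\kappa)$.

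\smallskip
{\em Proof of Lemma~\ref{switch}:}
We use $\mathrm{MIP}^*=\mathrm{RE}$ \cite{MIP} in the form stated in \cite[Sec.~3]{MS}. From $M$ one can compute a finite two-player game with uniformly distributed questions and the following properties.
\begin{itemize}
\item If $M$ halts, it has a perfect finite-dimensional synchronous strategy. That is, there are projective measurements $\{E^x_a\}_a$ with $E^x_aE^y_b=0$ whenever the answers $(a,b)$ lose on the questions $(x,y)$.
\item Otherwise, no quantum strategy wins with probability greater than $\frac12$.
\end{itemize}

Take a vertex for each player, question and answer. For each player and question, let the answers form an edge. For each losing tuple, form an edge from its two vertices and a new slack vertex. Finally, add a vertex $\bar s$ to all these edges, and add the edge $\{s_M,\bar s\}$.

Taking $E_{\bar s}=1$ and all other variables zero gives the scalar solution. A perfect synchronous strategy gives a solution with $E_{s_M}=I$.

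For the second claim, put $E=E_{s_M}$ and assume $\tau(E)>0$. In this paragraph the constants are computable from the game. The hypotheses give $\|E_v-EE_vE\|=O(\rho)$ for $v\ne\bar s$. On the range of $E$, with its normalized trace, the operators $EE_vE$ therefore satisfy the measurement and orthogonality relations up to $\rho'=O(\rho/\sqrt{\tau(E)})$.

A change of size $O(\rho')$ makes them exact positive operator measurements. To do this, conjugate by $\max(\Sigma,I)^{-1/2}$, where $\Sigma$ is their sum, and assign the remainder to one answer. Let the players use these measurements on a maximally entangled state, transposed for the second player. They lose with probability $O(\rho')$. If $M$ does not halt, this probability is at least $\frac12$, and so $\tau(E)\le C_M\rho^2$.

\end{document}
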